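# SUMS OF $\ell_p$ SPACES AND THEIR UNIFORM STRUCTURES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every $1<p<\infty$, $p\ne2$, the space $\ell_p\oplus\ell_2$ is uniformly homeomorphic to a continuum of mutually nonisomorphic Banach spaces. Together with theorems of Johnson–Lindenstrauss–Schechtman and Kalton–Randrianarivony, this settles which finite sums of reflexive $\ell_p$ spaces are determined by their uniform structure. We obtain the same conclusion for the Schatten class $S_p$, $p\neq2$, and for $\ell_p(\ell_q)$, $p\neq q$, whenever $p$ is not strictly between $2$ and $q$.

## 0. Introduction

A Banach space is *determined by its uniform structure* if every Banach space uniformly homeomorphic to it is isomorphic to it. Johnson, Lindenstrauss and Schechtman [JLS, Theorems 2.1 and 2.2] proved that $\ell_p$, $1<p<\infty$, has this property. They proved the same for $\ell_{p_1}\oplus\dots\oplus\ell_{p_n}$ when the exponents are all smaller, or all larger, than $2$. Kalton and Randrianarivony [KR] showed that it is enough that no exponent equals $2$.

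The remaining case, which begins with $\ell_p\oplus\ell_2$, was singled out in [JLS, Section 8, Problem 1(d)]. It is recorded as open in [GLZ]; see [BaL] for a recent account of the subject. Spaces with several linear structures in one uniform class have been constructed in [Rib], [AL], [JLS], [Kal] and, recently, [Sua]. Here we show that this behavior occurs among the most familiar sequence spaces.

All exponents below lie in $(1,\infty)$, and $B_{p,q}=(\sum_{n}\ell_q^n)_{\ell_p}$.

**Main Theorem.** *Each of the following spaces is uniformly homeomorphic to $2^{\aleph_0}$ mutually nonisomorphic Banach spaces:*

(a) *$\ell_{p_1}\oplus\dots\oplus\ell_{p_n}$, where $n\ge2$, the exponents are distinct, and one of them is $2$;*

(b) *$\ell_q\oplus B_{p,q}$ and $\ell_p(\ell_q)$, where $p>\max(2,q)$ or $p<\min(2,q)$;*

(c) *$\ell_2(\ell_p)$ and the Schatten class $S_p$, where $p\ne2$.*

In view of [JLS] and [KR], a sum $\ell_{p_1}\oplus\dots\oplus\ell_{p_n}$ with distinct exponents is therefore **determined by its uniform structure if and only if $n=1$ or no $p_k$ equals $2$**. In particular, Problem 1(d) of [JLS] has a negative answer for every $1<p<\infty$, $p\neq2$. The cardinal $2^{\aleph_0}$ is the largest possible for a separable space. Part (b) shows that the phenomenon does not require the presence of $\ell_2$.

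The examples are built from quotient maps $Q$ of finite dimensional $L_p$ spaces onto Hilbert spaces. These maps have almost additive liftings of bounded norm, but no linear liftings of bounded norm. The first fact produces the homeomorphisms and the second rules out isomorphisms. The difficulty is to obtain the correct local structure as well. For this, $Q$ has to be close in $L_2$ to an operator which is well bounded on $L_p$.

Section 1 constructs such maps, using a Markov chain and free projections. In section 2 we assemble them into spaces $Y_A$. Section 3 gives the homeomorphisms and section 4 distinguishes the linear structures. Section 5 states what is left open.

The gluing of Mazur maps in section 3 follows the method of Ribe [Rib] and Aharoni–Lindenstrauss [AL], in the homogeneous form developed in [Ben], [JLS, Section 5] and [Kal]. For $q=2$ our spaces live in Rosenthal's space $X_p$. The obstruction we exploit is related to Alspach's observation [Als, Remark 1.4] that vectors in certain complemented subspaces of $X_p$ split into an $\ell_p$ part and an $\ell_2$ part, though perhaps not linearly.

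Spaces are real, and "homogeneous" means positively homogeneous. Standard facts (Pitt's theorem, the decomposition method, $B_{p,2}\cong\ell_p$) can be found in [LT]. **From now on $p>2$ and $1<q<p$ are fixed**; the other ranges will come from duality. The letter $C$ denotes constants depending only on $p$ and $q$.

## 1. Quotient maps without good linear liftings

The subspace $H$ in the next statement always carries the $L_2$ norm.

**Proposition 1.1.** *For every $\lambda\ge1$ there is $\Lambda=\Lambda(\lambda)$ with the following property. Given $\varepsilon>0$ and $\max(2,q)<r<p$, there are a finite probability space $\Omega$, a subspace $H\subset L_2(\Omega)$ with $\dim H\ge1/\varepsilon$ and orthogonal projection $Q$, and a linear operator $T$ on $L_2(\Omega)$, such that:*

(i) *$\|h\|_r\le C\|h\|_2$ and $\|h\|_p\le\Lambda\|h\|_2$ for $h\in H$;*

(ii) *$\|Qf\|_2\le C\|f\|_q+\varepsilon\|f\|_p$ for all $f$;*

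(iii) *$\|Tf\|_p\le C\|f\|_p$ and $\|(T-Q)f\|_{\max(2,q)}\le\varepsilon\|f\|_p$ for all $f$;*

(iv) *$|\operatorname{tr}QS|\le\lambda^{-1}\|S\|\dim H$ for every linear $S:H\to L_p(\Omega)$.*

The proof needs two lemmas. The first provides arbitrarily many orthogonal decompositions such that no vector is concentrated with respect to more than a few of them.

**Lemma 1.2.** *Let $N\ge2$ and $D\geq 1$. There are a finite dimensional Hilbert space $V$ and, for each $i\le D$, nonzero orthogonal projections $P^i_1,\dots,P^i_N$ on $V$ with sum $I$, with the following property. For every Hilbert space $V'$, every $h\in V\otimes V'$ and $2\le u\le p$,*
$$\sum_{i=1}^D\Big(N^{u/2-1}\sum_{a=1}^N\|(P_a^i\otimes I)h\|^u-\|h\|^u\Big)\le C_0N^{u/2-1}\|h\|^u. \tag{1.1}$$
*Here $C_0$ depends only on $p$. Each summand on the left is nonnegative.*

**Proof.** Write $\mathbb E$ for the average over $a\le N$. We first arrange that, for all real arrays $(x^i_a)$ with $\mathbb Ex^i=0$ for every $i$,
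$$\Big\|\sum_{i,a}x_a^iP_a^i\Big\|\le3\max_{i,a}|x_a^i|+3\Big(\sum_i\mathbb E(x^i)^2\Big)^{1/2}. \tag{1.2}$$

Split $\mathbb C^{Nn}$ into $N$ coordinate blocks of dimension $n$, and conjugate this decomposition by $D$ independent Haar unitaries. By strong asymptotic freeness [CM], the left side of (1.2) converges almost surely, as $n\to\infty$, to $\|\sum_i y_i\|$. Here the $y_i$ are free self-adjoint variables distributed as the $x^i$. For centered free self-adjoint variables, Voiculescu's inequality [Voi] states that
$$\Big\|\sum y_i\Big\|\le\max\|y_i\|+2\Big(\sum\tau(y_i^2)\Big)^{1/2}.$$
The arrays form a finite dimensional space, so the convergence is uniform on its unit sphere. Thus (1.2) holds for some $n$ and some unitaries. Let $V$ be $\mathbb C^{Nn}$, regarded as a real space.

Let $\|h\|=1$ and set $f_i(a)=N\|(P^i_a\otimes I)h\|^2-1$. Then $\mathbb Ef_i=0$ and $-1\le f_i\le N-1$. The $i$-th summand of (1.1) is $\mathbb E(1+f_i)^{u/2}-1$, which is nonnegative by Jensen's inequality. Put
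$$g_i=\min(f_i,1),\qquad x^i=g_i-\mathbb Eg_i,\qquad \sigma=\sum_i\mathbb Ef_ig_i=\sum_i\mathbb E\min(f_i^2,|f_i|).$$
We have $\sigma=\sum_{i,a}x^i_a\langle(P^i_a\otimes I)h,h\rangle$ and $g_i^2\le f_ig_i$. So (1.2) gives $\sigma\le6+3\sqrt\sigma$, and hence $\sigma\le20$. It remains to note that for $-1\le f\le N-1$,
$$(1+f)^{u/2}-1-\tfrac u2f\le CN^{u/2-1}\min(f^2,|f|).\qquad\blacksquare$$

Let $\mathcal H=V^{\otimes m}$, and call the elements of $[m]=\{1,\dots,m\}$ *places*. A *coloring* is a map $c:[m]\to\{0,1,\dots,D\}$, where the value $0$ means "uncolored". Suppose that $c$ has $k$ colored places. For a map $\omega$ from these places to $[N]$, let $P^c_\omega$ be the tensor product of the $P^{c(t)}_{\omega(t)}$ at the colored places and the identity elsewhere. Define
$$|h|_{c,u}=\Big(N^{-k}\sum_\omega\big(N^{k/2}\|P^c_\omega h\|\big)^u\Big)^{1/u}.$$
Then $|h|_{c,2}=\|h\|$. For $u\ge2$, uncoloring a place does not increase $|h|_{c,u}$.

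**Lemma 1.3.** *Let $c'$ be obtained from $c$ by changing the places independently. Each place receives the color $i$ with probability at most $\kappa$, for $1\le i\le D$, and is otherwise left as it was. Then for $2\le u\le p$,*
$$\mathbb E|h|^u_{c',u}\le\exp\big(C_0\kappa mN^{u/2-1}\big)\,|h|^u_{c,u}.$$

**Proof.** Fix a place, and let $c_i$ be $c$ with the value at that place replaced by $i$. Apply (1.1) to each vector $P^{c_0}_\omega h$ and sum over $\omega$. This gives
$$\sum_{i=1}^D\big(|h|^u_{c_i,u}-|h|^u_{c_0,u}\big)\le C_0N^{u/2-1}|h|^u_{c_0,u},$$
with nonnegative summands. Since $|h|_{c_0,u}\le|h|_{c,u}$, the random change at this place multiplies the expectation by at most $1+C_0\kappa N^{u/2-1}$. Now treat the $m$ places in succession. $\blacksquare$

**Proof of Proposition 1.1.** Fix $J\ge2$ with $2\cdot2^{-(J-2)/p}\le1/\lambda$. We shall take $N$, then $D$, then $m$ sufficiently large. Put $\theta=N^{p/2-1}$, $\kappa=4/(\theta m)$ and $C_1=4C_0$.

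*Step 1: a Markov chain.* Let $\xi$ be the random subset of $[m]$ which contains each place independently with probability $\kappa$. Let $\pi$ be the probability that $\xi\neq\emptyset$, and let $\nu$ be the law of $\xi$ given this event. For large $N$ we have $2/\theta\le\pi\le4/\theta<1/9$.

A *stack* of height $j\in\{0,\dots,J\}$ is a sequence $w=(\xi_1,\dots,\xi_j)$ of nonempty subsets of $[m]$. Give it the probability
$$\mu_0(w)=\gamma\pi^j\nu(\xi_1)\cdots\nu(\xi_j),$$
where $\gamma\ge1/2$ is the normalizing constant. Consider the following step:

- with probability $\pi/(1+\pi)$, append a set with law $\nu$, doing nothing if $j=J$;
- with probability $1/(1+\pi)$, delete the last set, doing nothing if $j=0$.

Its transition operator $M_0$ is reversible with respect to $\mu_0$, and
$$(1+\pi)\langle M_0g,g\rangle=\mu_0(\emptyset)g(\emptyset)^2+2\pi\sum_{|w|<J,\ \xi}\mu_0(w)\nu(\xi)g(w)g(w\xi)+\pi\sum_{|w|=J}\mu_0(w)g(w)^2 .$$
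Since $\mu_0(w\xi)=\pi\mu_0(w)\nu(\xi)$, the Cauchy–Schwarz inequality bounds the last two terms together by $3\sqrt\pi\|g\|_2^2$ in absolute value. So $M_0$ is within $3\sqrt\pi$ of an operator of rank one. As it fixes the constants, its norm on the functions of mean zero is at most $3\sqrt\pi$.

A *configuration* $L$ consists of $D$ stacks, one for each color. Let $\mu=\mu_0^{\otimes D}$ and $M=M_0^{\otimes D}$. The norm of $M$ on functions of mean zero is again at most $3\sqrt\pi$.

Let $\Sigma$ be the set of configurations in which all the sets, in all the stacks, are pairwise disjoint. Then
$$1-\mu(\Sigma)\le(DJ)^2m(\kappa/\pi)^2\le4(DJ)^2/m,$$
which tends to $0$ as $m\to\infty$. Assume that $\mu(\Sigma)\ge1/2$, and put $\bar\mu=\mu(\cdot\,|\,\Sigma)$. For $L\in\Sigma$, let $c_L$ give color $i$ to the places occurring in stack $i$, and leave the other places uncolored. We write $|h|_{L,u}$ and $P^L_\omega$ for the objects attached to $c_L$.

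*Step 2: two estimates.* We claim that for $h\in\mathcal H$,
$$\sum_{L'\in\Sigma}M(L,L')|h|^p_{L',p}\le e^{C_1}|h|^p_{L,p}\qquad(L\in\Sigma), \tag{1.3}$$
$$\sum_{L\in\Sigma}\mu(L)|h|^u_{L,u}\le\exp\big(C_1JN^{(u-p)/2}\big)\|h\|^u\qquad(2\le u\le p). \tag{1.4}$$

Given a set $I$ of colors, a *round* consists of the following. Take independent copies $\xi^i$, $i\in I$, of $\xi$, and append each nonempty $\xi^i$ to stack $i$. At the same time, give color $i$ to every place which belongs to $\xi^i$ and to none of the other new sets. By Lemma 1.3, a round multiplies the expected value of $|h|_{c,u}^u$ by at most $\exp(C_1N^{(u-p)/2})$.

The appending part of a step of $M$ is a round, with $I$ containing each stack of height less than $J$ independently with probability $1/(1+\pi)$. If the step leads from $L\in\Sigma$ to $L'\in\Sigma$, then $c_{L'}$ is obtained from the recolored $c_L$ by uncoloring some places. This proves (1.3).

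To sample from $\mu$, begin with empty stacks and use $J$ stages. At stage $j$, a stack of height $j-1$ grows with probability
$$\mu_0(|w|\ge j)/\mu_0(|w|\ge j-1)\le\pi.$$
So each stage is a round with a suitable random $I$. If the final configuration $L$ belongs to $\Sigma$, the final coloring is $c_L$. This proves (1.4).

Let $\mathcal E_u$ be the space of functions $f:\Sigma\to\mathcal H$, with
$$\|f\|_u^u=\int|f(L)|^u_{L,u}\,d\bar\mu(L).$$
Thus $\mathcal E_2=L_2(\bar\mu;\mathcal H)$. Identify $\mathcal H$ with the constant functions, and put
$$\mathcal Qf=\int f\,d\bar\mu,\qquad \mathcal Tf(L)=\sum_{L'\in\Sigma}M(L,L')f(L').$$
By convexity, reversibility and (1.3),
$$\|\mathcal Tf\|_p^p\le\sum_{L,L'\in\Sigma}\bar\mu(L')M(L',L)|f(L')|^p_{L,p}\le e^{C_1}\|f\|_p^p. \tag{1.5}$$
By Step 1,
$$\|\mathcal T-\mathcal Q\|_{\mathcal E_2\to\mathcal E_2}\le3\sqrt\pi+1-\mu(\Sigma). \tag{1.6}$$

*Step 3: the trace.* Let $d=\dim\mathcal H$, and let $S:\mathcal H\to\mathcal E_p$ have norm at most $1$. Put $S_Lh=(Sh)(L)$ and $\varphi(L)=d^{-1}\operatorname{tr}S_L$. Let $j_i(L)$ be the height of stack $i$.

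Fix $i$. Choose an orthonormal basis of $\mathcal H$ consisting of joint eigenvectors of the projections $P^i_a$ at all $m$ places. At least $j_i(L)$ places have color $i$ in $c_L$. Hence, for a vector $e$ of this basis, $P^L_\omega e\ne0$ for at most a proportion $N^{-j_i(L)}$ of the $\omega$'s. Hölder's inequality gives
$$|\langle h,e\rangle|^p\le\theta^{-j_i(L)}|h|^p_{L,p}\qquad(h\in\mathcal H).$$
Take $h=S_Le$, integrate over $L$, and average over $e$. We get $\int\theta^{j_i}|\varphi|^pd\bar\mu\le1$. Since $\varphi$ does not depend on the basis, we can also average over $i$:
$$\int\Theta|\varphi|^pd\bar\mu\le1,\qquad\text{where }\ \Theta=\frac1D\sum_{i=1}^D\theta^{j_i}\ge1.$$

Under $\mu$, the variables $\theta^{j_i}$ are independent, are bounded by $\theta^J$, and have mean at least $\gamma(\pi\theta)^J\ge2^{J-1}$. By Chebyshev's inequality, $\bar\mu(\Theta<2^{J-2})\le2\theta^{2J}/D$. So for large $D$, independently of $m$,
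$$d^{-1}|\operatorname{tr}\mathcal QS|=\Big|\int\varphi\,d\bar\mu\Big|\le\Big(\int\Theta^{-1/(p-1)}d\bar\mu\Big)^{1-1/p}\le2\cdot2^{-(J-2)/p}\le\frac1\lambda. \tag{1.7}$$

*Step 4: scalar functions.* Let $\Omega$ consist of the triples $(L,\omega,\zeta)$. Here $L$ has law $\bar\mu$; given $L$, the map $\omega$ is uniform among its $N^{k}$ possibilities, $k=k(L)$; and $\zeta$ is an independent uniform element of $\{\pm1\}^d$. Fix an orthonormal basis $(e_b)$ of $\mathcal H$ and set
$$\iota f(L,\omega,\zeta)=N^{k/2}\sum_b\zeta_b\langle P^L_\omega f(L),e_b\rangle .$$
Then $\iota:\mathcal E_2\to L_2(\Omega)$ is an isometry. Khintchine's inequality gives $\|\iota f\|_u\le\sqrt u\|f\|_u$ for $u\ge2$, and Bessel's inequality gives $\|\iota^*g\|_p\le\|g\|_p$. Put
$$H=\iota\mathcal H,\qquad Q=\iota\mathcal Q\iota^*,\qquad T=\iota\mathcal T\iota^*.$$

We have $\dim H\ge N$. For large $N$, (i) follows from (1.4), with $\Lambda=\sqrt p\,(2e^{C_1J})^{1/p}$. Property (iv) follows from (1.7), and the first half of (iii) from (1.5). By (1.6), $T-Q$ is as small as we wish on $L_2$. Also $\|(T-Q)f\|_r\le C\|f\|_p$, so Hölder's inequality gives the second half of (iii).

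For (ii), let $h\in\mathcal H$ be a unit vector and put $\rho(L,\omega)=N^{k/2}\|P^L_\omega h\|$. Then $\int\rho^2=1$, and by (1.4) we can make $\int\rho^r$ as close to $1$ as we wish, uniformly in $h$. The function $t^r-1-\frac r2(t^2-1)$ is nonnegative for $t\geq0$ and is at least $c_rt^2$ for $t\ge2$, where $c_r>0$. We may therefore assume that
$$\|1_{\{\rho>2\}}\iota h\|_2^2=\int_{\{\rho>2\}}\rho^2\le\varepsilon^2.$$
Khintchine's inequality gives $\|1_{\{\rho\le2\}}\iota h\|_{q'}\le C$. Since $\|Qf\|_2=\sup_h\langle f,\iota h\rangle$, (ii) follows. $\blacksquare$

## 2. The spaces $Y_A$

We first record two consequences of taking $r$ close to $p$. The Mazur map
$$M_{u,v}f=\|f\|_u^{1-u/v}|f|^{u/v}\operatorname{sign}f$$
is a homogeneous, norm preserving bijection of $L_u$ onto $L_v$, with inverse $M_{v,u}$.

**Lemma 2.1.** *Let $\eta>0$, and let $r<p$ be sufficiently close to $p$. Let $\{u,v\}$ be $\{p,r\}$ or $\{p',r'\}$, and write $M=M_{u,v}$. Then on every probability space:*

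(i) *$\|Mf-Mg\|_v\le C\|f-g\|_u^{1/2}$ on the unit ball;*

(ii) *$\|M(f+g)-Mf-Mg\|_v\le\eta(\|f\|_u+\|g\|_u)$;*

(iii) *$\|Mf-f\|_2\le\eta\|f\|_u$ if $u,v>2$, and $\|Mf-f\|_v\le\eta\|f\|_2$ if $u,v<2$.*

**Proof.** Part (i) is the classical Hölder estimate [BL, Theorem 9.1]. Put $a=u/v$ and $\psi(t)=|t|^a\operatorname{sign}t$. The following hold uniformly as $a\to1$.

First, $\|Mf-\psi(f)\|_v=\big|\|f\|_u-\|f\|_u^a\big|=o(1)$ for $\|f\|_u\le1$. Next, by homogeneity and compactness,
$$|\psi(s+t)-\psi(s)-\psi(t)|\le o(1)(|s|+|t|)^a.$$
These two facts give (ii). Finally, fix $b>1$ with $2b<p$ and $bp'<2$. Then $|\psi(t)-t|\le o(1)(1+|t|^b)$, which together with the first fact gives (iii). $\blacksquare$

**Lemma 2.2.** *Let $\eta>0$ and $d\ge1$, and let $r<p$ be sufficiently close to $p$. Let $F$ be a subspace, of dimension at most $d$, of a space $H$ given by Proposition 1.1. Then there is a linear $S:F\to L_p(\Omega)$ with $\|Sh\|_p\le C\|h\|_2$ and $\|Sh-h\|_2\le\eta\|h\|_2$.*

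**Proof.** Let $\Delta=(\sum h_i^2)^{1/2}$, where $(h_i)$ is an orthonormal basis of $F$. Put $Sh=1_{\{\Delta\le K\}}h$. For a unit vector $h\in F$ we have $|h|\le\Delta$. So if $r\ge r_0=(p+2)/2$, then
$$\|Sh-h\|_2\le C(d/K^2)^{1/2-1/r_0},\qquad\|Sh\|_p^p\le K^{p-r}\|h\|_r^r.$$
Choose first $K$ and then $r$. $\blacksquare$

Let $(\lambda_n)$ be a sequence of positive integers which takes each value infinitely often, and put $\eta_n=e^{-4n}$. We apply Proposition 1.1 inductively with parameters $\lambda_n,r_n,\varepsilon_n$, obtaining $\Omega_n,H_n,Q_n,T_n$. Write $E_n=L_p(\Omega_n)$ and $d_n=\dim H_n$, with $d_0=1$.

At step $n$ we take $r_n$ so close to $p$ that Lemmas 2.1 and 2.2 hold with $\eta=\eta_n$ and $d=d_{n-1}$. We then take $\varepsilon_n\le\eta_n$ so small that
$$d_n\ge n\sum_{k<n}\dim E_k. \tag{2.1}$$

For $A\subset\mathbb N$, let $Y_A$ be the space of sequences $z=(z_n)_{n\in A}$, $z_n\in E_n$, with
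$$\|z\|=\max\Big\{\Big(\sum\|z_n\|_p^p\Big)^{1/p},\ \Big(\sum\|Q_nz_n\|_2^q\Big)^{1/q}\Big\}<\infty .$$
It is separable and reflexive. Let $Q_A:Y_A\to(\sum_{n\in A} H_n)_{\ell_q}$ be the contraction $z\mapsto(Q_nz_n)$. Write $B=B_{p,q}$, and recall that $B\cong\ell_p(B)$.

**Proposition 2.3.** *If $A$ is finite, the identity of $Y_A$ factors through $B$ with constant at most $C$.*

**Proof.** Let $\mathcal X$ be the space of sequences $(f_n)_{n\in A}$ with norm
$$\max\Big\{\Big(\sum\|f_n\|_p^p\Big)^{1/p},\Big(\sum\|f_n\|_q^q\Big)^{1/q}\Big\}.$$
Regard the $f_n$ as independent variables. This maps $\mathcal X$ into $L_p(\prod_{n\in A}\Omega_n;\ell_q(A))$, which is isometric to a norm one complemented subspace of $B$. The map has norm at most $C$ by Rosenthal's inequality [Ros], which says that
$$\mathbb E\Big(\sum\xi_n\Big)^t\le C_t\max\Big\{\sum\mathbb E\xi_n^t,\Big(\sum\mathbb E\xi_n\Big)^t\Big\}$$
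for independent $\xi_n\ge0$ and $t\geq1$; take $t=p/q$. Conditioning the $n$-th coordinate on $\Omega_n$ gives a left inverse, which is contractive because $q<p$.

It is therefore enough to factor the identity through $\mathcal X\oplus(\sum_{n\in A} E_n)_{\ell_p}$. Use the maps
$$z\mapsto\big((T_nz_n),(z_n)\big),\qquad\big((f_n),(g_n)\big)\mapsto(f_n+g_n-T_ng_n).$$
Their composition is the identity. They have norm at most $C$, because the $T_n$ are uniformly bounded on $L_p$ and, by Proposition 1.1,
$$\begin{aligned}
\|T_nz_n\|_q&\le C\|Q_nz_n\|_2+\eta_n\|z_n\|_p,\\
\|Q_nf_n\|_2&\le C\|f_n\|_q+\eta_n\|f_n\|_p,\\
\|Q_n(g_n-T_ng_n)\|_2&=\|Q_n(Q_n-T_n)g_n\|_2\le\eta_n\|g_n\|_p.\qquad\blacksquare
\end{aligned}$$

## 3. Uniform homeomorphisms between $Y_A\oplus B$ and $\ell_q\oplus B$

**Theorem 3.1.** *Let $A$ be infinite. Then $Y_A\oplus B$ is uniformly homeomorphic to $\ell_q\oplus B$, and $Y_A^*\oplus B^*$ is uniformly homeomorphic to $\ell_{q'}\oplus B^*$.*

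We begin with the gluing procedure. Let $(F_t)$ be a family of homogeneous bijections between two Banach spaces, indexed by an interval of length one. Call it *$(K,m)$-regular* if, for $\|x\|,\|y\|\le1$ and $\delta=\|x-y\|+|s-t|$,
$$\|F_sx-F_ty\|\le K\min\{\delta+e^{-2m},\ \delta^{1/K}\}, \tag{3.1}$$
and the same holds for the inverses. A single map is regarded as a constant family.

The following operations preserve regularity, with the same $m$ and with a new $K$ which does not depend on $m$.

- Composition, and the direct sum of two families. This is immediate from (3.1) and homogeneity.
- The $\ell_u$-sum of countably many copies of one family. Rescale (3.1) in the $i$-th coordinate by $\|x_i\|+\|y_i\|$, and use the inequalities of Minkowski and Hölder.
- The normalization $x\mapsto\|x\|F_tx/\|F_tx\|$, whose inverse is the normalization of $F_t^{-1}$. Use $\|F_tx\|\ge\|x\|/K$ and $\big\|a/\|a\|-b/\|b\|\big\|\le2\|a-b\|/\|a\|$.

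**Lemma 3.2.** *Let $(F_t)_{t\ge0}$ be homogeneous bijections between two Banach spaces. Suppose that, for a fixed $K$, the family $(F_t)_{m\le t\le m+1}$ is $(K,m)$-regular for $m=0,1,\dots$. Then the two spaces are uniformly homeomorphic.*

**Proof.** We may assume that the $F_t$ preserve norms. Put $\tau(x)=\log(1+\|x\|)$ and $\Psi x=F_{\tau(x)}x$. The inverse of $\Psi$ is $x\mapsto F_{\tau(x)}^{-1}x$, so by symmetry it suffices to estimate $\Psi$.

Let $\delta=\|x-y\|\le1$ and $R=1+\max(\|x\|,\|y\|)$. Then $|\tau(x)-\tau(y)|\le2\delta/R$, and both numbers lie in an interval $[m,m+2]$ with $e^{-m}\le2e/R$. Hence, with $K'$ depending only on $K$,
$$\|\Psi x-\Psi y\|\le K'R\min\{\delta/R+R^{-2},\ \delta^{1/K}\}\le K'\delta+K'\min\{R^{-1},R\delta^{1/K}\}\le2K'\delta^{1/(2K)}.\quad\blacksquare$$

**Proof of Theorem 3.1.** We treat the two assertions together, taking $u=p$ for the first and $u=p'$ for the second. Accordingly, let $v_n$ be $r_n$ or $r_n'$, and let $\mathcal B$ be $B$ or $B^*$. The index $n$ runs over $A$.

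*Step 1: the maps on the blocks.* Let $G_n=L_u(\Omega_n)\oplus_1H_n$. By Proposition 1.1(i) and its dual, the linear involutions
$$\sigma_n(f,h)=(f-Q_nf+h,\ Q_nf)$$
are uniformly bounded on $L_{v_n}(\Omega_n)\oplus_1H_n$. Define homogeneous involutions of $G_n$ by
$$\phi_n=(M_{v_n,u}\oplus I)\,\sigma_n\,(M_{u,v_n}\oplus I).$$
Then $\|\phi_nx\|\le C\|x\|$. By Lemma 2.1(i) and (ii), for $\|x\|,\|y\|\le1$,
$$\|\phi_nx-\phi_ny-\phi_n(x-y)\|\le C\min\{\eta_n,\|x-y\|^{1/4}\}\le Ce^{-2n}\|x-y\|^{1/8}. \tag{3.2}$$

Lemma 2.1(iii) gives two further estimates. If $u=p$ and $\phi_n(f,h)=(f',h')$, then
$$\|h'-Q_nf\|_2+\|Q_nf'-h\|_2\le C\eta_n\|(f,h)\|. \tag{3.3}$$
If $u=p'$ and $k\in H_n$, then
$$\|\phi_n(k,0)-(0,k)\|+\|\phi_n(0,k)-(k,0)\|\le C\eta_n\|k\|_2. \tag{3.4}$$

*Step 2: the maps on the tails.* We define two spaces $W$ and $Z$ of sequences $x=(x_n)$, where $x_n=(f_n,h_n)\in G_n$. For $u=p$, put
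$$\|x\|_W=\max\Big\{\Big(\sum\|x_n\|^p\Big)^{1/p},\Big(\sum\|Q_nf_n\|_2^q\Big)^{1/q}\Big\},$$
and define $\|x\|_Z$ in the same way with $h_n$ in place of $Q_nf_n$. Then
$$W\cong Y_A\oplus\Big(\sum H_n\Big)_{\ell_p}\cong Y_A\oplus\ell_p,\qquad Z\cong\Big(\sum E_n\Big)_{\ell_p}\oplus\Big(\sum H_n\Big)_{\ell_q}\cong\ell_p\oplus\ell_q.$$
For $u=p'$, put
$$\|x\|_W=\inf_{k_n\in H_n}\Big\{\Big(\sum\|x_n-(k_n,0)\|^{p'}\Big)^{1/p'}+\Big(\sum\|k_n\|_2^{q'}\Big)^{1/q'}\Big\},$$
and define $\|x\|_Z$ with $(0,k_n)$ in place of $(k_n,0)$. Up to equivalent norms, these are the duals of the preceding two spaces.

In both cases it is enough to show that $W\oplus\mathcal B\oplus\mathcal B$ and $Z\oplus\mathcal B\oplus\mathcal B$ are uniformly homeomorphic.

All four norms lie between $\sup\|x_n\|$ and $\sum\|x_n\|$, and the coordinate projections are contractive. Put $\Phi x=(\phi_nx_n)$. Then
$$\|\Phi x\|_Z\le C\|x\|_W,\qquad\|\Phi x\|_W\le C\|x\|_Z .$$
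For $u=p$ this follows from (3.3). For $u=p'$, take a nearly optimal decomposition $x_n=y_n+(k_n,0)$. By (3.2) and (3.4), $\phi_nx_n$ differs from $\phi_ny_n+(0,k_n)$ by at most $C\eta_n\|x\|_W$, and these errors are summable. The other inequality is proved in the same way.

Let $W_m,Z_m$ be the parts of $W,Z$ supported on $n\le m$, and let $W^m,Z^m$ be the parts supported on $n>m$. Summing (3.2), we get on the unit ball of $W^m$
$$\|\Phi x-\Phi y\|\le C\|x-y\|+Ce^{-2m}\|x-y\|^{1/8},$$
and likewise on the unit ball of $Z^m$. Thus $\Phi:W^m\to Z^m$ is a $(C,m)$-regular bijection.

*Step 3: the heads.* The spaces $W_m$ and $Z_m$ are uniformly isomorphic to uniformly complemented subspaces of $\mathcal B$. This follows from Proposition 2.3, the uniform complementation of Euclidean spaces in $\ell_p$ and $\ell_q$, and duality. Since $\mathcal B\cong\ell_u(\mathcal B)$, the decomposition method shows that $W_m\oplus\mathcal B$ and $Z_m\oplus\mathcal B$ are $C$-isomorphic to $\mathcal B$.

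Choose linear isomorphisms $\Gamma_m:W_m\oplus\mathcal B\to Z_m\oplus\mathcal B$ with $\|\Gamma_m^{\pm1}\|\le C$. Then
$$F_m=\Gamma_m\oplus\Phi|_{W^m}:\ W\oplus\mathcal B\to Z\oplus\mathcal B$$
is $(C,m)$-regular.

*Step 4: joining $F_m$ to $F_{m+1}$.* We have $F_{m+1}F_m^{-1}=g\oplus I_{Z^{m+1}}$, where $g$ is a $(C,m)$-regular bijection of $U=Z_{m+1}\oplus\mathcal B$. Identify the second copy of $\mathcal B$ with $\ell_u(U)$; the constant does not depend on $m$. Then $g\oplus I_{\mathcal B}$ becomes the map $(g,I,I,\dots)$ of $\ell_u(U)$.

Let $\rho_t$ be the rotation of $U\oplus U$ through the angle $\pi t/2$. For $0\le t\le1$, the family
$$c_t=(g\oplus I)\rho_t(g^{-1}\oplus I)\rho_t^{-1}$$
joins the identity to $g\oplus g^{-1}$. Therefore
$$(c_t\oplus c_t\oplus\cdots)\circ(I_U\oplus c_t\oplus c_t\oplus\cdots)$$
is a $(C,m)$-regular family joining the identity to $(g,I,I,\dots)$. Extend it by the identity on $Z^{m+1}$ and compose with $F_m\oplus I_{\mathcal B}$. The result is a $(C,m)$-regular family joining $F_m\oplus I_{\mathcal B}$ to $F_{m+1}\oplus I_{\mathcal B}$. Lemma 3.2 finishes the proof. $\blacksquare$

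## 4. Distinguishing the linear structures

Let $V_n$ be a bounded sequence of operators from finite dimensional Hilbert spaces into a Banach space $X$. Call it *admissible* if there is $k_0$ such that
$$\Big\|\sum_{n\in F}V_nh_n\Big\|\le|F|^{1/q}$$
for all unit vectors $h_n$ and all finite sets $F$ with $|F|\ge k_0$. Since $q>1$, every such sequence $(V_nh_n)$ is weakly null. In particular, $\|RV_n\|\to0$ for every compact operator $R$.

**Definition 4.1.** The space $X$ is *$q$-tame* if there is $K$ with the following property. For every admissible $(V_n)$, every operator $R:X\to\ell_q$ and every $\eta>0$, there are operators $V_n'$ into $X$ such that, for all large $n$,
$$\|V'_n\|\le K\quad\text{and}\quad\|R(V_n-V_n')\|\le\eta.$$

This property passes to isomorphic spaces and to finite direct sums.

**Theorem 4.2.** *Let $X$ be reflexive and $q$-tame, and suppose that it contains complemented copies of $\ell_q$ and of $B_{p,q}$. Then each of $X$ and $X^*$ is uniformly homeomorphic to $2^{\aleph_0}$ mutually nonisomorphic Banach spaces.*

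**Proof.** We have $X\cong X\oplus B\cong X\oplus\ell_q\oplus B$. By Theorem 3.1, $X$ is uniformly homeomorphic to $X\oplus Y_A$, and $X^*$ to $(X\oplus Y_A)^*$, for every infinite $A$.

Using an almost disjoint family inside each set $\{n:\lambda_n=j\}$, we get a family of $2^{\aleph_0}$ sets with the following property: for distinct members $A,A'$ and every $j$, the set
$$\mathbb M_j=\{n\in A\setminus A':\lambda_n=j\}$$
is infinite. By reflexivity, it suffices to show that the identity of $Y_A$ cannot factor through $X\oplus Y_{A'}$.

Suppose that $I_{Y_A}=\beta_1\alpha_1+\beta_2\alpha_2$, where $\alpha_1:Y_A\to X$ and $\alpha_2:Y_A\to Y_{A'}$ are contractions. Put $R_i=Q_A\beta_i$. These operators take values in a space isomorphic to $\ell_q$.

Fix $j$, let $\Lambda=\Lambda(j)$, and let $n$ run through $\mathbb M_j$. Let $\iota_n:H_n\to Y_A$ be the inclusion into the $n$-th coordinate. For unit vectors $h_n$,
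$$\Big\|\sum_{n\in F}\iota_nh_n\Big\|\le\max\{\Lambda|F|^{1/p},|F|^{1/q}\}.$$
So $(\iota_n)$ is admissible. By tameness, for large $n$ there are $V_n':H_n\to X$ with
$$\|V_n'\|\le K,\qquad\|R_1(\alpha_1\iota_n-V_n')\|\le1/4. \tag{4.1}$$

Now consider $U_n=\alpha_2\iota_n$. Since $n\notin A'$, we can write $U_n=U_n^-+U_n^+$, where the two parts take values in the coordinates $k<n$ and $k>n$. By (2.1),
$$\operatorname{rank}U_n^-\le d_n/n,\qquad\|U_n^-\|\le\Lambda. \tag{4.2}$$
The sequence $(Q_{A'}U_n)$ is admissible, with values in an $\ell_q$-sum of finite dimensional spaces. A gliding hump argument gives $\limsup\|Q_{A'}U_n\|\le1$.

For $k\in A'$ with $k>n$, the vectors $Q_k(U_nh)_k$, $h\in H_n$, form a subspace of $H_k$ of dimension at most $d_n\le d_{k-1}$. Let $S_{n,k}$ be the operator which Lemma 2.2 provides for this subspace, and put
$$U_n'h=\big(S_{n,k}Q_k(U_nh)_k\big)_{k\in A',\,k>n}.$$
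Since $q<p$, we have $\|U_n'\|\le C$ for large $n$. Also $\|Q_{A'}(U_n^+-U_n')\|\le\eta_n\Lambda$.

We claim that
$$\|R_2(U_n^+-U_n')\|\to0. \tag{4.3}$$
Indeed, let $y_n=(U_n^+-U_n')h_n$ with unit vectors $h_n$. The $y_n$ are bounded, their supports move to infinity, and $\|Q_{A'}y_n\|\to0$. So every subsequence has a further subsequence dominated by the unit vector basis of $\ell_p$. Pitt's theorem gives $\|R_2y_n\|\to0$, which proves (4.3).

Let $S_n:H_n\to E_n$ be the $n$-th coordinate of $\beta_1V_n'+\beta_2U_n'$. Then $I_{H_n}-Q_nS_n$ is the $n$-th coordinate of
$$R_1(\alpha_1\iota_n-V_n')+R_2U_n^-+R_2(U_n^+-U_n').$$
By (4.1)–(4.3), $\operatorname{tr}Q_nS_n\ge d_n/2$ for large $n$. Proposition 1.1(iv) now yields
$$j\le2\|S_n\|\le2K\|\beta_1\|+2C\|\beta_2\|.$$
The right side does not depend on $j$, a contradiction. $\blacksquare$

**Lemma 4.3.** *The space $\ell_p(\ell_q)$ is $q$-tame, and so is every $\ell_u$-sum of finite dimensional spaces, $1<u<\infty$. The spaces $\ell_2(\ell_p)$ and $S_p$ are $2$-tame.*

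**Proof.** Let $(V_n)$ and $R$ be as in Definition 4.1. Below, $h_n$ denotes a unit vector.

*Sums of finite dimensional spaces.* If $u\le q$, a gliding hump argument gives $\limsup\|V_n\|\le1$, and we take $V_n'=V_n$. If $u>q$, then $R$ is compact, and we take $V_n'=0$.

*The space $\ell_p(\ell_q)$.* Let $P_N$ project onto the first $N$ copies of $\ell_q$. By Pitt's theorem, $\|R(I-P_N)\|\to0$. So we can take $V_n'=P_NV_n$ with $N$ large, once we know that $\limsup_n\|P_NV_n\|\le1$ for every $N$.

Let $x_n=P_NV_nh_n$. Every subsequence has a further subsequence $(x_{n_i})$ whose $N$ components are almost disjointly supported and have convergent norms. Then $k^{-1/q}\|\sum_{i\le k}x_{n_i}\|\to\lim_i\|x_{n_i}\|$. By admissibility this limit is at most $1$.

*The space $S_p$.* Let $e_N$ be the projection of $\ell_2$ onto its first $N$ coordinates, and put
$$P_Nx=x-e_N^\perp xe_N^\perp=e_Nx+e_N^\perp xe_N.$$
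Normalized block diagonal sequences span $\ell_p$, so again $\|R(I-P_N)\|\to0$.

Let $x_n=e_NV_nh_n$. Every subsequence has a further subsequence with almost disjoint column supports, along which $x_{n_i}x_{n_i}^*$ converges to some $N\times N$ matrix $a$. Then
$$k^{-1/2}\Big\|\sum_{i\le k}x_{n_i}\Big\|\to\|a^{1/2}\|_p=\lim_i\|x_{n_i}\|,$$
so this limit is at most $1$. The same argument applies to $(V_nh_n)e_N$. Hence $\limsup_n\|P_NV_n\|\le2$, and we take $V_n'=P_NV_n$.

*The space $\ell_2(\ell_p)$.* Let $P_N$ project onto the first $N$ copies of $\ell_p$. Each $RP_N$ is compact. So it suffices to find $N$ with $\limsup_n\|(I-P_N)V_n\|\le2$, and to take $V'_n=(I-P_N)V_n$.

If there were no such $N$, we could choose $x_i=V_{n_i}h_{n_i}$ and $N_0<N_1<\cdots$ with $\|(P_{N_i}-P_{N_{i-1}})x_i\|>2$. The average of $\|\sum_{i\le k}\pm x_i\|^2$ over all signs would then be at least $4k$, contrary to admissibility. $\blacksquare$

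**Proof of the Main Theorem.** For (b) with $p>\max(2,q)$, the spaces $\ell_q\oplus B_{p,q}$ and $\ell_p(\ell_q)$ satisfy the hypotheses of Theorem 4.2, by Lemma 4.3. Their duals give the range $p<\min(2,q)$.

For (a) and (c), take $q=2$ and recall that $B_{p,2}\cong\ell_p$. Each space listed there, or its dual, is $2$-tame by Lemma 4.3 and contains complemented copies of $\ell_2$ and of some $\ell_p$ with $p>2$. So Theorem 4.2 applies again. $\blacksquare$

## 5. Problems

(1) The Main Theorem and [JLS] decide whether $\ell_p(\ell_q)$ is determined by its uniform structure except when $2<p<q$ or $q<p<2$. We do not know the answer in that range. The present building block cannot be used there, because for $p\le2$ every quotient map of $L_p$ onto a Hilbert space has a well bounded linear lifting, by Maurey's extension theorem.

(2) For $q=2$, the proof of Proposition 2.3 shows that $Y_A$ is isomorphic to a complemented subspace of $L_p$, so the method says nothing about $L_p$ itself. If a separable space contains complemented copies of $\ell_p$ and $\ell_2$ and is determined by its uniform structure, must it contain a complemented copy of Rosenthal's space $X_p$?
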